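\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\red}{\mathrm{red}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Spec}{Spec}
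\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Clop}{Clop}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Congruences of ramified covers of regular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11S15 (primary), 14G20, 14F20, 14G45, 11G20 (secondary)}

\begin{abstract}
Let $\fX$ be a regular formal scheme, complete along a Cartier divisor
$D$ of residue characteristic $p$. Assume that $D_\red$ is $F$-finite and
that all multiplicities of $D$ are at least $2$. We prove that the finite
\'etale covers of the generic fiber of $\fX$ with Abbes--Saito
ramification bounded by $D$, and their cohomology with coefficients prime
to $p$, depend only on the scheme $D$. The singularities of $D_\red$ are
arbitrary, and the characteristic of $\fX$ is allowed to change. This
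extends Deligne's theorem on close local fields to every dimension. For a
regular proper scheme $\cX$ over a complete discrete valuation ring, it
follows that $\cX$ modulo $\pi^{m}$ determines the arithmetic fundamental
group modulo ramification of level $m$, and the part of slope $<m$ of the
$\ell$-adic cohomology of the generic fiber.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cO_K$ be a complete discrete valuation ring with uniformizer $\pi$
and residue characteristic $p>0$. Let $\cX$ be a regular scheme, proper
and flat over $\cO_K$, and put
\[\cX_N:=\cX\times_{\Spec\cO_K}\Spec(\cO_K/\pi^{N+1}).\]
For the minimal regular model of an elliptic curve, Liu and Lu \cite{LL}
compare the schemes $\cX_N$ with the Galois action on the infinitesimal
fibers of the minimal model over a wildly ramified extension $L/K$. Their
Theorem 7.3 answers a question of Mazur by recovering the former from the
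latter, and their Proposition 7.6 goes in the other direction. In both
statements a truncation of $\cO_L$ is part of the data, and the loss of
precision grows with the discriminant. Behind these results lies a more
basic question: \emph{how much of the Galois theory of the generic fiber
is contained in the scheme $\cX_N$?}

For $\cX=\Spec\cO_K$ with perfect residue field, the answer is Deligne's
theorem \cite{De}: a truncation of $\cO_K$ determines the quotient of the
absolute Galois group $G_K$ by a ramification subgroup, and it does not
matter whether $K$ has characteristic $0$ or $p$. Deligne's method is to
reduce the equation of $\cO_L$ and lift it to the other ring. It does not
apply in higher dimension, where the normalization of a regular scheme in
a cover need be neither flat nor a complete intersection. We prove that
the conclusion holds nevertheless.

Let $\fX$ be a regular noetherian formal scheme with an invertible ideal
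of definition, which defines a divisor $D=\sum m_iD_i$. We call $\fX$ a
\emph{regular lifting} of the scheme $D$. Let $\fX_\eta$ be its generic
fiber and let $K_i$ be the complete discrete valuation field at the
generic point of $D_i$. A finite \'etale cover of $\fX_\eta$ is
\emph{bounded by $D$} if, for every $i$, the ramification group
$G_{K_i}^{m_i}$ of Abbes and Saito acts trivially on it.
\medskip

{\sc Theorem \ref{main}}\ \ {\it Suppose that $p$ is nilpotent on $D$,
that $D_\red$ is $F$-finite, and that $m_i\ge2$ for all $i$. Then the
category of covers of $\fX_\eta$ bounded by $D$ is determined by the
scheme $D$. So is the \'etale cohomology of $\fX_\eta$ with coefficients
in a locally constant sheaf of order prime to $p$ which is bounded by
$D$.}
\medskip

The word ``determined'' has a functorial meaning here. We attach to the
scheme $D$ a presheaf $D^\natural$ on perfectoid spaces, without choosing
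a lifting. Every regular lifting gives a map $\fX_\eta\to D^\natural$,
and pull-back along this map identifies the covers of $D^\natural$ with
the covers of $\fX_\eta$ bounded by $D$.

Nothing is assumed about the singularities of $D_\red$, nor about the
degree or the Galois group of the covers. For instance, let $g=y^2-x^3$.
The rings $\bZ_p[[x,y]]/(p-g^2)$ and $\bF_p[[x,y]]$ are regular liftings
of $\bF_p[[x,y]]/(g^2)$, so after inverting $g$ they have the same covers
of slope $<2$ along the cusp. For models over $\cO_K$ we obtain the
following answer to the question above.
\medskip

{\sc Theorem \ref{models}}\ \ {\it Suppose the residue field of $K$ is
$F$-finite and let $N\ge1$. Then the
$\cO_K/\pi^{N+1}$-scheme $\cX_N$ determines the quotient of
$\pi_1(\cX_K)$ which classifies the covers bounded by $\cX_N$, together
with its map to $G_K/G_K^{N+1}$. It also determines the representations
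$\rH^i(\cX_{K^s},\bZ_\ell)^{G_K^{N+1}}$ for all $i$ and all $\ell\ne p$.}
\medskip

No discriminant or different enters. In particular $\cX_1$ determines the
tame part of the cohomology, however singular the special fiber is. For a
curve, $\cX_N$ determines the Tate module and the field $L$ of
semi-stable reduction as soon as $N$ exceeds the last upper break of
$L/K$ (Corollary~\ref{curves}).
\medskip

The paper is arranged as follows. The examples of \S\ref{examples} show
that the bound on the ramification cannot be relaxed, and that normality
cannot replace regularity. We define $D^\natural$ in \S\ref{points}. The
proof of Theorem~\ref{main} occupies \S\S\ref{discs}--\ref{covers} and
has three steps.

(1) The fibers of $\fX_\eta\to D^\natural$ are twisted polydiscs, along
which the untilt varies as well as the point. They have the same
connectedness and prime-to-$p$ cohomology as polydiscs
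(Propositions~\ref{fiber} and~\ref{acyclic}). So a cover descends to
$D^\natural$ if it is constant along these fibers.

(2) Over the generic point of $D_i$, constancy along the fiber is
equivalent to the condition of Abbes and Saito
(Proposition~\ref{generic}).

(3) Constancy over the generic points implies constancy everywhere
(Proposition~\ref{purity}). Here the regularity of $\fX$ allows us to
reduce to an estimate on Taylor coefficients in characteristic $p$.

We apply the theorem to models over $\cO_K$ in \S\ref{regular-models}. In
\S\ref{log} we deduce a logarithmic version for normal crossings
divisors, which in dimension one is exactly Deligne's statement.
\medskip

The closest earlier work is in dimension one. Hiranouchi and Taguchi
\cite{HT} asked whether Deligne's theorem holds for imperfect residue
fields, and Hattori \cite{Ha} proved that it does when $p=0$ in the
truncated ring. He compared the tubular neighborhoods of \cite{AS} in the
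two characteristics by adjoining $p$-power roots and tilting, and this
idea is used in step (1). We do not need $p=0$ on $D$, but we do need
$F$-finiteness, which he does not. In higher dimension, Elkik's theorem
\cite{El} transports any single cover of an affine scheme at some
precision depending on the cover. Kisin \cite{Ki} proved local constancy
of Galois representations in $p$-adic families, and Nakayama \cite{Na}
showed that nearby cycles of log smooth families depend only on the log
special fiber. For smooth varieties in characteristic $p$ with a normal
crossings boundary, Saito \cite{Sa} expresses bounded ramification by
means of a dilatation of $X\times X$. Our twisted polydiscs are a
substitute for that dilatation when there is no base field. The
definition of covers of $D^\natural$ is modelled on prismatic crystals
\cite{BS}, and the passage to characteristic $p$ through a tower of
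$p$-power degree is in the manner of \cite{CS}.
\medskip

\noindent{\bf Convention}\ A \emph{cover} is a finite \'etale cover. A
scheme of characteristic $p$ is \emph{$F$-finite} if its Frobenius is
finite. For a complete discrete valuation field $K$ of residue
characteristic $p$, the groups $G_K^a$ are the non-logarithmic
ramification groups of \cite{AS}. Thus $G_K^1$ is the inertia group and
$G_K^a$ is pro-$p$ for $a>1$. If the residue field is perfect, $G_K^a$ is
the group of index $a-1$ in the classical upper numbering. We use the
following description (\cite{AS}, \S3.1 and Theorem 3.3).

\begin{itemize}
\item[(AS)] Let $L$ be a finite \'etale $K$-algebra and write
$\cO_L=\cO_K[b_1,\dots,b_r]/(g_1,\dots,g_s)$. Then $G_K^a$ acts trivially
on $\mathrm{Hom}_K(L,K^s)$ if and only if the subdomain
$\{v_K(g_l)\ge a\text{ for all }l\}$ of the closed unit polydisc has
$[L:K]$ geometric connected components.
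\end{itemize}

\section{Two examples}\label{examples}

\begin{example}
Let $K=\bF_p((t))$, let $m\ge2$ with $p\nmid m-1$, and let
$D=\Spec\bF_p[t]/(t^m)$. The automorphism $\sigma:t\mapsto t+t^m$ is the
identity on $D$. Let $Y$ be the cover $y^p-y=t^{1-m}$. The group $G_K^a$
acts trivially on $Y$ exactly when $a>m$. We have
\[\sigma(t^{1-m})\equiv t^{1-m}+(1-m)\pmod{t},\]
so $\sigma^*Y$ is the twist of $Y$ by a non-trivial unramified character,
and is not isomorphic to $Y$. Hence Theorem~\ref{main} becomes false if
$G_{K_i}^{m_i}$ is replaced by $G_{K_i}^{a}$ for any $a>m_i$.
\end{example}

\begin{example}
Let $p\ne2$ and $n\ge1$. Consider the elliptic curves of \cite{LL},
Example 6.9:
\[y^2=(x^2+\pi^{2n+1})(x+1),\qquad y^2=(x^2+\pi^{2n+2})(x+1).\]
These equations define normal models which agree modulo $\pi^{2n+1}$. The
$2$-torsion of the first curve generates a ramified quadratic extension
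of $K$, and that of the second is unramified. So for normal models, no
fixed precision determines even the tame part of
$\rH^1(\cX_{K^s},\bZ/2)$.
\end{example}

\section{Exact points of a thick divisor}\label{points}

\begin{definition}
A scheme $D$ is a \emph{thick divisor} if it has a regular lifting, $p$
is nilpotent on $D$, the scheme $D_\red$ is $F$-finite, and every
irreducible component $D_i$ has multiplicity $m_i\ge2$.
\end{definition}

Regular local rings are factorial, so the minimal primes of each local
ring $\cO_{D,z}$ are principal. The generic fiber $\fX_\eta$ of a regular
lifting is the adic space of its analytic points. If $\fX=\Spf A$ and $D$
is defined by $\pi\in A$, then $\fX_\eta=\Spa(A[1/\pi],A)$, and its
covers are the finite \'etale $A[1/\pi]$-algebras.

We recall what we need about perfectoid spaces. A \emph{test space} is an
affinoid perfectoid space $S=\Spa(R,R^+)$ of characteristic $p$; a second
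one will be written $S'=\Spa(R',R'^+)$. Presheaves are presheaves on test
spaces, with the set-theoretic conventions of \cite{Sch}. For a presheaf
$Z$ we put
\[\Cov(Z)=\lim_{S\to Z}\Cov(S),\qquad \Clop(Z)=\lim_{S\to Z}\Clop(S),\]
where $\Cov$ is the category of covers and $\Clop$ is the set of open and
closed (``clopen'') subsets. Cohomology means v-cohomology. We use the
following facts from \cite{Sch}.

\begin{itemize}
\item Covers satisfy v-descent (Proposition 9.7). So $\Cov(Z)$,
$\Clop(Z)$ and the cohomology of $Z$ depend only on the
v-sheafification of $Z$.
\item On a locally spatial diamond, the \'etale cohomology and the
v-cohomology of a locally constant sheaf agree (Propositions 14.7 and
14.8).
\item A cofiltered limit of spatial diamonds is spatial, its topological
space is the limit, and its \'etale cohomology is the colimit (Lemma
11.22 and Proposition 14.9).
\item The diamond $\Spd$ of a Tate Huber pair over $\bZ_p$ is spatial. An
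analytic adic space over $\bZ_p$ has the same topological space, \'etale
site and covers as its diamond (Proposition 15.4 and Lemma 15.6).
\end{itemize}

A morphism of covers $Y_1\to Y_2$ is a clopen subset of $Y_1\times Y_2$
of degree one over $Y_1$. This gives the following principle.

\begin{itemize}
\item[(G)] If $Z'\to Z$ induces a bijection
$\Clop(Y)\to\Clop(Y\times_ZZ')$ for every cover $Y$ of $Z$, then
$\Cov(Z)\to\Cov(Z')$ is fully faithful.
\end{itemize}

An element $\xi=\sum p^n[c_n]$ of $W(R^+)$ is \emph{primitive} if $c_0$
is topologically nilpotent and $c_1$ is a unit. The untilts $S^\sharp$ of
$S$ correspond to the ideals generated by a primitive element, through
$\theta:W(R^+)\to R^{\sharp+}=W(R^+)/\xi$. Every primitive element of
$\ker\theta$ generates it (\cite{SW}, \S6.2).

\begin{lemma}\label{units}
Let $B$ be a ring, let $\tau_1,\dots,\tau_r\in B$ and $m_i\ge2$. Suppose
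that $\varpi=\prod\tau_i^{m_i}$ lies in the Jacobson radical of $B$.
\begin{enumerate}[{\rm(1)}]
\item If $\tau_i'\equiv\tau_i\pmod\varpi$, then
$\tau_i'\in\tau_iB^\times$.
\item Suppose that $B=W(R^+)$, that $\varpi$ is topologically nilpotent
and that $\xi$ is primitive. Then every element of $\xi+\varpi B$ is
primitive. If $\xi'\in(\xi,\varpi)$ is primitive, then
$(\xi',\varpi)=(\xi,\varpi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\varpi=\tau_i\gamma$ with
$\gamma=\tau_i^{m_i-1}\prod_{j\ne i}\tau_j^{m_j}$. Then $\varpi$ divides
$\gamma^2$, so $\gamma$ is in the Jacobson radical, and
$\tau_i'=\tau_i(1+b\gamma)$ for some $b$.

(2) Let $\kappa$ be the residue field of a maximal ideal of $R^+$. In the
discrete valuation ring $W(\kappa)$, primitive elements have valuation
$1$. The image of $\varpi$ is not a unit, so it has valuation at least
$2$. Hence $\xi+b\varpi$ has valuation $1$ in every $W(\kappa)$, and is
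primitive. If $\xi'=c\xi+b\varpi$ is primitive, then $c$ is a unit in
every $W(\kappa)$, hence a unit.
\end{proof}

\begin{definition}\label{exact}
Let $D$ be a thick divisor and $S$ a test space. A \emph{truncated point}
of $D$ is a pair $(J,\varphi)$ where
\begin{itemize}
\item $J=(\xi,\varpi)$ is an ideal of $W(R^+)$, with $\xi$ primitive and
with $\varpi$ mapping to a pseudo-uniformizer of the untilt $S^\sharp$
defined by $\xi$;
\item $\varphi$ is a morphism $\Spec W(R^+)/J\to D$.
\end{itemize}
It is \emph{exact} if $\xi$ and $\varpi$ can be chosen so that the
following holds at every point of $S^\sharp$. Let $V$ be the valuation
ring of the point, and let $z\in D$ be the image of the closed point of
$\Spec V/\varpi$. Let $t_1,\dots,t_r$ generate the minimal primes of
$\cO_{D,z}$, with multiplicities $m_i$, and let $\tau_i\in V$ lift
$\varphi^*t_i$. Then
\[\textstyle\prod_i\tau_i^{m_i}\,V=\varpi V.\]
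We denote by $D^\natural(S)$ the set of exact points.
\end{definition}

By Lemma~\ref{units}(1), the condition does not depend on the choice of
the $t_i$ and the $\tau_i$. The ideal $J$ is a finitely generated ideal
of definition of $W(R^+)$, and it contains a power of $p$. Extension of
ideals makes $D^\natural$ a presheaf. It depends only on the scheme $D$.

Let $\fX$ be a regular lifting of $D$. Let $\fX^\diamond(S)$ be the set
of untilts $S^\sharp$ equipped with a morphism
$y:\Spf R^{\sharp+}\to\fX$ such that the ideal of $D$ pulls back to the
ideal generated by a pseudo-uniformizer $\varpi$. The v-sheafification of
$\fX^\diamond$ is the diamond of $\fX_\eta$. Taking for $J$ the kernel of
$W(R^+)\to R^{\sharp+}/\varpi$, and for $\varphi$ the reduction of $y$,
we get a map
\[q:\fX^\diamond\to D^\natural.\]

\begin{lemma}\label{functor}
Let $\fY\to\fX$ be a morphism between regular liftings of thick divisors
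$E$ and $D$, such that $D$ pulls back to $E$. A truncated point of $E$ is
exact if and only if its image in $D$ is exact.
\end{lemma}

\begin{proof}
Work in the local rings of $\fY$ and $\fX$, with local equations
$\prod s_j^{n_j}$ of $E$ and $\prod t_i^{m_i}$ of $D$. By factoriality,
$t_i$ maps to $\epsilon_i\prod_js_j^{a_{ij}}$, with $\epsilon_i$ a unit
and $\sum_im_ia_{ij}=n_j$. If $\sigma_j\in V$ lifts the image of $s_j$,
the image of $t_i$ lifts to a unit multiple $\tau_i$ of
$\prod_j\sigma_j^{a_{ij}}$. Then $\prod\tau_i^{m_i}$ and
$\prod\sigma_j^{n_j}$ generate the same ideal.
\end{proof}

In this situation we thus have a map $E^\natural\to D^\natural$. It
commutes with $q$ and depends only on the morphism of schemes $E\to D$.

\section{From exact points to polydiscs}\label{discs}

In this section $\fX$ is a regular lifting of a thick divisor $D$. For
$S\to D^\natural$ we study the fiber
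\[\Delta_S:=S\times_{D^\natural}\fX^\diamond.\]

We first choose coordinates, using two known results. Let $\Lambda$ be a
noetherian $\bF_p$-algebra generated over $\Lambda^p$ by $x_1,\dots,x_d$.
By Gabber's construction (\cite{Ga}, Remark 13.6), $\Lambda$ is a
quotient of a regular noetherian ring with $p$-basis $x_1,\dots,x_d$.
Next, a ring with such a $p$-basis is the reduction of a $p$-adically
complete flat $\bZ_p$-algebra $P$. Fix lifts $x_j\in P$ of the $p$-basis.
Then $P/p^n$ is formally \'etale over $(\bZ/p^n)[x]$ for all $n$
(\cite{BM}, \S\S1.1--1.2). In other words:

\begin{itemize}
\item[(L)] Let $B$ be a ring, complete for a finitely generated ideal
$\fb$ containing a power of $p$. A homomorphism $P\to B/\fb$ lifts
uniquely to $B$ once lifts of the images of the $x_j$ are prescribed.
\end{itemize}

In particular, a homomorphism from $P/p$ to a perfect ring $R^+$ has a
\emph{canonical lift} $P\to W(R^+)$, which sends each $x_j$ to a
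Teichm\"uller representative.

\begin{lemma}\label{chart}
Every $z\in D$ has an affine neighborhood $\Spf A$ in $\fX$ for which
there are a noetherian ring $P$ and elements
$x_1,\dots,x_d,f,t_1,\dots,t_r\in P$ with the following properties.
\begin{enumerate}[{\rm(1)}]
\item We have $A=P/f$. The $t_i$ define the components of $D$ in
$\Spf A$, the element $\pi=\prod t_i^{m_i}$ defines $D$, and $P$ is
complete for $\fa=(f,\pi)$.
\item The ring $P$ is flat over $\bZ_p$, and $A^\flat:=P/p$ is regular
with $p$-basis $x_1,\dots,x_d$.
\item The canonical lift $P\to W(A^\flat_\perf)$ sends $f$ to
$[c_0]+p[c_1]+\cdots$ with $c_1$ a unit.
\item The ideal of $D_\red$ in $A^\flat$ is generated by a non-zero
divisor $w$.
\end{enumerate}
We call these data a \emph{chart}.
\end{lemma}

\begin{proof}
Start with any affine neighborhood $\Spf A$. The ring $A/p$ is
$F$-finite, since it is noetherian and complete along an ideal with
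$F$-finite quotient. Let $x_1,\dots,x_e\in A$ be a regular system of
parameters at $z$, and let $x_{e+1},\dots,x_d$ lift a $p$-basis of
$k(z)$. By Nakayama's lemma, after shrinking, the $x_j$ generate $A/p$
over its $p$-th powers. The two results above give a ring $P$ satisfying
(2) and a surjection $P\to A/p$. By (L) this lifts to a surjection
$P\to A$ preserving the $x_j$. Replace $P$ by its completion along the
ideal of $D$. From now on, shrinking means inverting an element of $P$
which does not vanish at $z$ and completing again. These operations
preserve (2).

The regular ring $A^\flat$ has a $p$-basis of $d$ elements and $k(z)$ has
one of $d-e$ elements. So $\dim A^\flat_z=e$, and $P_z$ is regular of
dimension $e+1$. Since $p$ lies in the maximal ideal of $A_z$, after
shrinking the kernel of $P\to A$ contains an element
\[f=p-\textstyle\sum_{j\le e}x_jf_j.\]
The canonical lift $P_z\to W(k(z)_\perf)$ kills $x_1,\dots,x_e$, so it
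sends $f$ to $p$. Therefore $c_1$ does not vanish at $z$, and $f$ is a
regular parameter of $P_z$. As $\dim A_z=e$, it generates the kernel at
$z$. After shrinking we obtain (1) and (3). Finally $D$ has pure
codimension two in $\Spec P$ and $p$ vanishes on $D_\red$. So $D_\red$ is
a divisor in the regular scheme $\Spec A^\flat$, and a last shrinking
gives (4).
\end{proof}

Fix a chart. Let $T$ be the test space which represents
$\Spd(A^\flat[1/w],A^\flat)$. A map $S\to T$ is a continuous homomorphism
$A^\flat\to R^+$ sending $w$ to a pseudo-uniformizer. Let
$\alpha:P\to W(R^+)$ be its canonical lift and put
\[\xi=\alpha(f),\qquad \tau_i=\alpha(t_i),\qquad
\varpi=\alpha(\pi)=\textstyle\prod\tau_i^{m_i}.\]
By (3) the element $\xi$ is primitive, and by (4) the ideal
$J=(\xi,\varpi)$ is an ideal of definition. So $A\to W(R^+)/\xi$ is a
point of $\fX^\diamond(S)$. This defines maps
\[T\to\fX^\diamond\to D^\natural.\]
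We say that $S\to D^\natural$ is \emph{framed} when a lift to $T$ has
been given, for some chart.

\begin{lemma}\label{framed}
Fix charts covering $D$. Every $S\to D^\natural$ can be framed
v-locally on $S$.
\end{lemma}

\begin{proof}
Let $(J,\varphi)$ be the point, with $J=(\xi_0,\varpi_0)$ as in
Definition~\ref{exact}. After covering $S$ by rational subsets, we may
assume that $\varphi$ lands in one chart. Lift $\varphi^*x_j$ to
$R^{\sharp+}$. After a v-cover the lifts have compatible $p$-power roots,
so they are of the form $\theta([a_j])$ with $a_j\in R^+$. By (L), the
map $P\to W(R^+)/J$ lifts to $\alpha:P\to W(R^+)$ with
$\alpha(x_j)=[a_j]$. This is the canonical lift of its reduction modulo
$p$, and $\alpha(\fa)\subseteq J$. In particular $\alpha(f)$ is
primitive.

By exactness, $\varpi=\alpha(\pi)$ and $\varpi_0$ have the same valuation
at every point of $S^\sharp$. Hence $J=(\xi_0,\varpi)$, and
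Lemma~\ref{units}(2) gives $J=(\alpha(f),\varpi)$. So $\alpha(\fa)$
generates an ideal of definition, and $w$ maps to a pseudo-uniformizer of
$R$. This is the required framing.
\end{proof}

Let $S$ be framed. By (L) there is a homomorphism
$P\to P[[v_1,\dots,v_d]]$ with $x_j\mapsto x_j+v_j$ which is the identity
modulo $(v)$. Write it as $g\mapsto\sum g_\beta v^\beta$. Let
$W(R^+)\langle u\rangle$ be the $J$-adic completion of
$W(R^+)[u_1,\dots,u_d]$ and define
\[\alpha_u:P\to W(R^+)\langle u\rangle,\qquad
\alpha_u(g)=\sum_\beta\alpha(g_\beta)\varpi^{|\beta|}u^\beta.\]
Then $\alpha_u\equiv\alpha\pmod\varpi$. In particular
$F:=\alpha_u(f)$ is congruent to $\xi$ modulo $\varpi$.

\begin{proposition}\label{fiber}
Let $S$ be framed.
\begin{enumerate}[{\rm(1)}]
\item For $S'\to S$, the $S'$-points of $\Delta_S$ over $S$ are the
untilts $S'^\sharp$ equipped with $u\in(R'^{\sharp+})^d$ such that
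$F(u)=0$ in $R'^{\sharp+}$.
\item Let $\Delta_{S,n}\to\Delta_S$ parametrize the choices of a $p^n$-th
root of each $u_j$. Then $\Delta_S$ and $\Delta_{S,n}$ are spatial
diamonds, and $\varprojlim_n\Delta_{S,n}$ is the perfectoid closed
polydisc $\bB_S$, whose points over $S'\to S$ are $(R'^+)^d$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the same letters for elements of $W(R^+)$ and for their images in
$W(R'^+)$ and $R'^{\sharp+}$.

(1) Suppose $F(u)=0$. Then $\xi\in\varpi R'^{\sharp+}$, so $\varpi$
generates an ideal of definition and is a pseudo-uniformizer of
$R'^\sharp$. The map $g\mapsto\alpha_u(g)(u)$ kills $f$. It defines
$y:A\to R'^{\sharp+}$ with $y\equiv\alpha\pmod\varpi$. By
Lemma~\ref{units}(1), $y(\pi)$ is a unit multiple of $\varpi$. If $\xi'$
defines the untilt, the ideal attached to $y$ is therefore
$(\xi',\varpi)$. It contains $\xi$, so it equals $(\xi,\varpi)$ by
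Lemma~\ref{units}(2). Thus $q(y)$ is the given point of $D^\natural$.

Conversely, let $y:A\to R'^{\sharp+}$ lie over the given point. Then
$y\equiv\alpha\pmod{y(\pi)}$. By Lemma~\ref{units}(1), applied to the
elements $y(t_i)$, the element $\varpi$ is a unit multiple of $y(\pi)$.
So $y(x_j)=\alpha(x_j)+\varpi u_j$ for unique $u_j\in R'^{\sharp+}$. By
the uniqueness in (L), $y(g)=\alpha_u(g)(u)$ for all $g\in P$. Taking
$g=f$ gives $F(u)=0$.

(2) Let $Q$ be the $\varpi$-adic completion of
$W(R^+)\langle u\rangle/(F)$, and note that $JQ=\varpi Q$. Continuous
maps $W(R^+)\to R'^{\sharp+}$ correspond to continuous maps
$R^+\to R'^+$. So (1) says that $\Delta_S=\Spd(Q[1/\varpi],Q)$. The same
holds for $\Delta_{S,n}$ with $Q[u^{1/p^n}]$ in place of $Q$.

A point of the limit is an untilt together with
$u^\flat\in(R'^+)^d$ such that $\theta$ kills $F([u^\flat])$. For any
$u^\flat$, the element $F([u^\flat])\in\xi+\varpi W(R'^+)$ is primitive
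by Lemma~\ref{units}(2). So there is exactly one such untilt.
\end{proof}

Denote the projections by $\rho_n:\Delta_{S,n}\to\Delta_S$ and
$\rho:\bB_S\to\Delta_S$. They are surjective. The equation $u=0$ defines
the \emph{zero section} $S\to\Delta_S$. Since perfectoid rings are
reduced, $\rho_n$ and $\rho$ are isomorphisms over it.

\begin{proposition}\label{acyclic}
Let $S$ be framed.
\begin{enumerate}[{\rm(1)}]
\item The map $\Clop(S)\to\Clop(\Delta_S)$ is bijective.
\item The functor $\rho^*:\Cov(\Delta_S)\to\Cov(\bB_S)$ is fully
faithful.
\item For a locally constant sheaf $\mathcal F$ on $S$ of finite order
prime to $p$, the maps
$\rH^i(S,\mathcal F)\to\rH^i(\Delta_S,\mathcal F)$ are bijective.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The map $\bB_S\to S$ has a section and connected geometric fibers. So
$\Clop(S)\to\Clop(\bB_S)$ is bijective. It factors through
$\Clop(\Delta_S)\to\Clop(\bB_S)$, which is injective because $\rho$ is
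surjective.

For (2) and (3) we make a remark about $\rho_n$. Locally on $\Delta_S$
for the v-topology, the polynomials $X^{p^n}-u_j$ split into linear
factors. So v-locally $\rho_n$ has sections $s_1,\dots,s_{p^{nd}}$ which
list the points of each geometric fiber, with their multiplicities as
roots. It follows that any base change of $\rho_n$ maps a clopen set $U$
onto a clopen set: v-locally the image is $\bigcup_ls_l^{-1}(U)$.

(2) Let $Y$ be a cover of $\Delta_S$ and let $U$ be clopen in $\rho^*Y$.
By quasi-compactness, $U$ comes from a clopen set $U_n$ of $\rho_n^*Y$.
The images in $Y$ of $U_n$ and of its complement are clopen. Their
intersection $V$ has no point over the zero section, since $\rho_n$ is an
isomorphism there. The image of $V$ in $\Delta_S$ is then clopen and
misses the zero section, so it is empty by (1). Hence $V$ is empty, and
$U$ is the preimage of a clopen subset of $Y$. We conclude by (G).

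(3) The geometric fibers of $\rho_n$ are finite disjoint unions of
geometric points, so its higher direct images vanish. For a section
$\sigma$ of $\rho_{n*}\rho_n^*\mathcal F$, the sum $\sum_ls_l^*\sigma$
does not depend on the choice of the $s_l$, as one sees at geometric
points. It therefore descends and defines a map
$\rho_{n*}\rho_n^*\mathcal F\to\mathcal F$. The composite with
$\mathcal F\to\rho_{n*}\rho_n^*\mathcal F$ is multiplication by $p^{nd}$,
which is invertible. So $\rH^i(\Delta_S,\mathcal F)$ injects into each
$\rH^i(\Delta_{S,n},\mathcal F)$, and hence into their colimit
$\rH^i(\bB_S,\mathcal F)$. Finally, closed polydiscs over a geometric
point are acyclic for coefficients prime to $p$ \cite{Hu}, so the
composite $\rH^i(S,\mathcal F)\to\rH^i(\bB_S,\mathcal F)$ is bijective.
\end{proof}

\begin{corollary}\label{descent}
\begin{enumerate}[{\rm(1)}]
\item For every presheaf $M$ over $D^\natural$, the map
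$\Clop(M)\to\Clop(M\times_{D^\natural}\fX^\diamond)$ is bijective.
\item The functor $q^*:\Cov(D^\natural)\to\Cov(\fX_\eta)$ is fully
faithful. A cover $Y$ lies in its essential image if and only if, for
every chart, $Y|_{\Delta_T}$ is the pull-back of a cover of $T$.
\item For a locally constant sheaf $\mathcal F$ on $D^\natural$ of finite
order prime to $p$, we have
$\RG(D^\natural,\mathcal F)=\RG(\fX_\eta,q^*\mathcal F)$.
\end{enumerate}
\end{corollary}

\begin{proof}
A test space over a framed test space is framed. So
Proposition~\ref{acyclic}(1), Lemma~\ref{framed} and v-descent give (1)
when $M$ is a test space. The general case follows by taking the limit
over $S\to M$.

By (1) and (G), the functor $q^*$ is fully faithful, and so is
$\Cov(S)\to\Cov(\Delta_S)$ for every $S\to D^\natural$. The condition in
(2) is clearly necessary. If it holds, then $Y|_{\Delta_S}$ descends to
$S$ for every framed $S$, and the descent is unique up to unique
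isomorphism. By Lemma~\ref{framed} and v-descent the same is true for all
$S\to D^\natural$. These covers form an object of $\Cov(D^\natural)$
whose pull-back is $Y$.

Finally, Proposition~\ref{acyclic}(3) and Lemma~\ref{framed} show that
$\mathcal F\to\mathrm Rq_*q^*\mathcal F$ is an isomorphism on the v-site,
which gives (3).
\end{proof}

\section{Congruences of covers}\label{covers}

Fix a chart. Each component $D_i$ meeting it is a prime divisor of the
regular scheme $\Spec A^\flat$, and so defines a discrete valuation $v_i$
of $A^\flat$. Let $C_i$ be the completed algebraic closure of the
corresponding complete valued field. We get framed points
\[S_i=\Spa(C_i,\cO_{C_i})\to T.\]

\begin{proposition}\label{generic}
A cover $Y$ of $\fX_\eta$ is trivial over $\Delta_{S_i}$ if and only if
$G_{K_i}^{m_i}$ acts trivially on $Y$.
\end{proposition}

\begin{proof}
Write $S=S_i$. The point $S\to T\to\fX^\diamond$ consists of an
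algebraically closed field $C^\sharp$ and a map
$y:A\to\cO_{C^\sharp}$. Modulo the maximal ideals, $y$ agrees with
$A^\flat\to\cO_{C_i}$. So the center of $y$ is the generic point of
$D_i$, and $y$ extends to an embedding of valued fields
$K_i\to C^\sharp$. The element $\varpi=y(\pi)$ has valuation $m_i$.

Shrinking $\fX$ around the generic point of $D_i$ does not change
$\Delta_S$. We may thus assume that $\fX=\Spf A$ and that $D$ is
irreducible. Let $B$ be the normalization of $A$ in $Y$; it is finite
over $A$. If $\fq$ is a prime of $B$ minimal over $\pi$, then $B_\fq$ is
a discrete valuation ring and $B/\fq$ is an $F$-finite domain. On a dense
open subset of $V(\fq)$, the ideal $\fq$ is locally principal and $B/\fq$
is regular, so $B$ is regular there. After shrinking again we may assume
that $B$ is regular. Then $\fY=\Spf B$ is a regular lifting of the thick
divisor $E=\Spec B/\pi$, and $\fY_\eta=Y$.

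Put $M=E^\natural\times_{D^\natural}S$. The fiber product
$M\times_{E^\natural}\fY^\diamond$ is the restriction of $Y$ to
$\Delta_S$. So Corollary~\ref{descent}(1), applied to $\fY$, gives
\[\Clop(Y|_{\Delta_S})=\Clop(M).\]
For $S'\to S$, let $S'^\sharp$ be the untilt over $C^\sharp$. By
Lemma~\ref{functor}, the points of $M$ over $S'\to S$ are the $A$-algebra
homomorphisms $B\to R'^{\sharp+}/\varpi$.

Write $B=A[b_1,\dots,b_r]/(g_1,\dots,g_s)$. Let $\cT$ be the subdomain
$\{|g_l|\le|\varpi|\text{ for all }l\}$ of the closed unit polydisc over
$C^\sharp$. Reduction modulo $\varpi$ gives a map $\cT^\diamond\to M$.
The lifts of a given $S'$-point of $M$ are the tuples $b+\varpi v$, where
$b$ is one lift and $v$ is arbitrary. So
$\cT^\diamond\times_MS'$ is a closed polydisc over $S'^\sharp$, and has
the same clopen subsets as $S'$. Passing to the limit over $S'\to M$, we
get
\[\Clop(M)=\Clop(\cT).\]

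Thus $Y|_{\Delta_S}$ and $\cT$ have the same number of connected
components. Since $\Delta_S$ is connected, $Y|_{\Delta_S}$ is trivial if
and only if this number is the degree of $Y$. But $B\otimes_A\cO_{K_i}$
is the ring of integers of $Y_{K_i}$, and $\cT$ is the base change to
$C^\sharp$ of the subdomain in (AS) for $a=m_i$.
\end{proof}

\begin{proposition}\label{purity}
If a cover $Y$ of $\fX_\eta$ is trivial over each $\Delta_{S_i}$, then
$Y|_{\Delta_T}$ is the pull-back of a cover of $T$.
\end{proposition}

\begin{proof}
Let $Y_T$ be the restriction of $Y|_{\Delta_T}$ to the zero section. By
Proposition~\ref{acyclic}(2), it suffices to show that the pull-backs of
$Y$ and of $Y_T$ to $\bB_T$ are isomorphic. Now $\bB_T$ is the diamond of
the noetherian Tate ring
\[\Lambda=A^\flat\langle u_1,\dots,u_d\rangle[1/w].\]
It consists of the series in $A^\flat[1/w][[u]]$ whose coefficients tend
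to $0$ for the $w$-adic topology. Isomorphisms between our two covers are
represented by a finite \'etale $\Lambda$-algebra $H$. The identity over
$u=0$ is a homomorphism $H\to A^\flat[1/w]$. As $H$ is \'etale, it lifts
uniquely to a $\Lambda$-algebra homomorphism
\[\sigma:H\to A^\flat[1/w][[u]].\]
We show that $\sigma$ takes values in $\Lambda$.

Both covers are trivial over $\bB_{S_i}$. So the identity over $u=0$
extends to a $\Lambda$-algebra homomorphism $H\to C_i\langle u\rangle$.
By uniqueness, this agrees with $\sigma$ in $C_i[[u]]$. Hence, if
$h\in H$ and $\sigma(h)=\sum c_\beta u^\beta$, we have
$v_i(c_\beta)\to\infty$ for each $i$. The $v_i$ are the valuations at the
finitely many primes minimal over $w$, and $A^\flat$ is normal. So an
element $c\in A^\flat[1/w]$ with $v_i(c)\ge n\,v_i(w)$ for all $i$ lies
in $w^nA^\flat$. Therefore $c_\beta\to0$, and $\sigma(h)\in\Lambda$.
\end{proof}

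\begin{theorem}\label{main}
Let $D$ be a thick divisor and let $\fX$ be a regular lifting of $D$.
\begin{enumerate}[{\rm(1)}]
\item The functor $q^*$ is an equivalence from $\Cov(D^\natural)$ to the
category of covers of $\fX_\eta$ bounded by $D$.
\item For every locally constant sheaf $\mathcal F$ on $D^\natural$ of
finite order prime to $p$, it induces an isomorphism
$\RG(D^\natural,\mathcal F)\simeq\RG(\fX_\eta,q^*\mathcal F)$.
\end{enumerate}
In particular, if $\fX_o$ is another regular lifting of $D$, the covers
of $\fX_\eta$ and of $\fX_{o,\eta}$ bounded by $D$ form canonically
equivalent categories, and corresponding sheaves of order prime to $p$
have canonically isomorphic cohomology.
\end{theorem}

\begin{proof}
Full faithfulness and (2) are in Corollary~\ref{descent}. If $Y$ comes
from $D^\natural$, then $Y|_{\Delta_{S_i}}$ comes from the geometric
point $S_i$ and is trivial. So $Y$ is bounded by $D$, by
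Proposition~\ref{generic}. Conversely, if $Y$ is bounded by $D$, then
Propositions~\ref{generic} and~\ref{purity} verify the condition of
Corollary~\ref{descent}(2) for every chart.
\end{proof}

When the normalization in a cover is regular, the equivalence is given by
reducing and lifting, as it is for Deligne.

\begin{proposition}\label{normalization}
Let $\Spf A$ and $\Spf A_o$ be regular liftings of a thick divisor $D$,
defined by $\pi$ and $\pi_o$. Let $Y$ and $Y_o$ be corresponding covers
bounded by $D$, and let $B$ and $B_o$ be the normalizations of $A$ and
$A_o$ in them. If $B$ is regular, then so is $B_o$, and
$B/\pi\simeq B_o/\pi_o$ over $\cO(D)$.
\end{proposition}

\begin{proof}
Since $A$ and $B$ are regular, $A\to B$ is finite and syntomic. So
$B/\pi$ lifts to a syntomic $A_o$-algebra (\cite{St}, Tag 07M8). Its
completion $B_1$ is finite and flat over $A_o$, of the same rank as $B$.
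The elements $\pi$ and $\pi_o$ lie in the square of every maximal ideal.
Hence $B_1$ and $B$ have the same embedding dimension and the same
dimension at each maximal ideal, and $B_1$ is regular. So $\Spf B$ and
$\Spf B_1$ are two regular liftings of $E=\Spec B/\pi$.

The pull-back of $Y$ to $B[1/\pi]$ has the diagonal section. By
Theorem~\ref{main} for $E$ and the map $E^\natural\to D^\natural$, the
pull-back of $Y_o$ to $B_1[1/\pi_o]$ has a corresponding section. This is
a morphism $h:\Spec B_1[1/\pi_o]\to Y_o$ over $A_o[1/\pi_o]$. It is
finite and flat, so its image is clopen. The diagonal section factors
through the corresponding clopen subset of $Y$, which is therefore all of
$Y$. So $h$ is surjective, and by comparing ranks it is an isomorphism.
As $B_1$ is normal, $B_1=B_o$.
\end{proof}

\section{Congruences of regular models}\label{regular-models}

Let $K$ be a complete discrete valuation field with $F$-finite residue
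field of characteristic $p$. Let $\cX$ be a connected regular scheme,
proper and flat over $\cO_K$, and let $N\ge1$. Then $\cX_N$ is a thick
divisor, and the completion of $\cX$ along it is a regular lifting. By
GAGA and \cite{Hu}, \S3.7, its generic fiber has the same covers and the
same cohomology as the scheme $\cX_K$.

Let $e_i$ be the multiplicities of the components of the special fiber.
Denote by $\Pi_N(\cX)$ the quotient of $\pi_1(\cX_K)$ by the closed
normal subgroup generated by the images of the groups
$G_{K_i}^{(N+1)e_i}$. It classifies the covers bounded by $\cX_N$. Every
cover is bounded by some $\cX_N$, so
$\pi_1(\cX_K)=\varprojlim_N\Pi_N(\cX)$. Also
$\Pi_N(\Spec\cO_K)=G_K/G_K^{N+1}$. Homomorphisms of fundamental groups
are understood up to conjugation.

Let $K_o$ and $\cX_o$ be a second such field and scheme, and fix an
isomorphism
\[\psi:\cO_K/\pi^{N+1}\simeq\cO_{K_o}/\pi_o^{N+1}.\]

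\begin{theorem}\label{models}
The isomorphism $\psi$ identifies $G_K/G_K^{N+1}$ with
$G_{K_o}/G_{K_o}^{N+1}$. Every morphism $g:\cX_{o,N}\to\cX_N$ compatible
with $\psi$ induces, functorially:
\begin{enumerate}[{\rm(1)}]
\item a homomorphism $\Pi_N(\cX_o)\to\Pi_N(\cX)$ over this group;
\item for every finite $\Pi_N(\cX)$-module $\mathcal F$ of order prime to
$p$, equivariant maps
\[\rH^i(\cX_{K^s},\mathcal F)^{G_K^{N+1}}\to
\rH^i(\cX_{o,K_o^s},g^*\mathcal F)^{G_{K_o}^{N+1}},\]
and likewise with coefficients in $\bZ_\ell$ or $\bQ_\ell$ for
$\ell\ne p$.
\end{enumerate}
In particular, these maps are isomorphisms if $g$ is an isomorphism.
\end{theorem}

\begin{proof}
Put $D=\Spec\cO_K/\pi^{N+1}$. The first assertion is Theorem~\ref{main}
for $D$. By Lemma~\ref{functor}, a truncated point of $\cX_N$ or of
$\cX_{o,N}$ is exact if and only if its image in $D$ is. So $g$ induces a
map $\cX_{o,N}^\natural\to\cX_N^\natural$ over $D^\natural$, whether or
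not it lifts. Now (1) follows from Theorem~\ref{main}(1).

Let $L/K$ be a finite Galois extension fixed by $G_K^{N+1}$, and let
$L_o/K_o$ correspond to it. They come from the same cover of
$D^\natural$. Let $Z_L$ be the pull-back of this cover to
$\cX_N^\natural$. Applying Theorem~\ref{main}(2) to the direct image of
$\mathcal F|_{Z_L}$, we get
$\rH^i(Z_L,\mathcal F)=\rH^i(\cX_L,\mathcal F)$, and similarly for
$\cX_o$. So $g$ induces maps
\[\rH^i(\cX_L,\mathcal F)\to\rH^i(\cX_{o,L_o},g^*\mathcal F)\]
which are equivariant and compatible with enlarging $L$. The colimit of
the left side is the cohomology of $\cX$ over the fixed field of
$G_K^{N+1}$. This group is pro-$p$ because $N\ge1$, so by
Hochschild--Serre the colimit is
$\rH^i(\cX_{K^s},\mathcal F)^{G_K^{N+1}}$. The same holds on the right.
The $\ell$-adic statements follow by passing to the limit.
\end{proof}

By Proposition~\ref{normalization}, corresponding extensions satisfy
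$\cO_L/\pi^{N+1}\simeq\cO_{L_o}/\pi_o^{N+1}$. So the identification
preserves the inertia group, and hence its pro-$p$ Sylow subgroup. Taking
$N=1$, we see that $\cX_1$ determines the invariants of wild inertia in
$\rH^i(\cX_{K^s},\bZ_\ell)$.

\begin{corollary}\label{curves}
Suppose the residue field is algebraically closed. Let $\cX$ and $\cX_o$
be regular models of smooth projective geometrically connected curves.
Let $L/K$ and $L_o/K_o$ be the smallest extensions over which their
Jacobians have semi-stable reduction. Suppose that $N\ge1$ exceeds every
break of $L/K$ in the classical upper numbering, and that
$\cX_N\simeq\cX_{o,N}$ compatibly with $\psi$. Then the rational
$\ell$-adic Tate modules of the two Jacobians are isomorphic
representations of $G_K/G_K^{N+1}$. Moreover $L_o$ corresponds to $L$,
and $\cO_L/\pi^{N+1}\simeq\cO_{L_o}/\pi_o^{N+1}$.
\end{corollary}

\begin{proof}
Let $V=\rH^1(\cX_{K^s},\bQ_\ell)$ and define $V_o$ in the same way. The
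subgroup $G_L$ consists of the elements of $G_K$ acting unipotently on
$V$ (\cite{SGA7}, IX, \S\S3--4). By hypothesis it contains the pro-$p$
group $G_K^{N+1}$, which therefore acts trivially on $V$. By
Theorem~\ref{models}, $V$ is isomorphic to the subspace of $V_o$ fixed by
$G_{K_o}^{N+1}$. The two curves have the same genus, because their
special fibers are isomorphic. So $V\simeq V_o$. It follows that $L_o$
corresponds to $L$, and Proposition~\ref{normalization} gives the last
assertion.
\end{proof}

For an elliptic curve with conductor exponent $c$, the hypothesis on $N$
is that $N\ge1$ and $2N>c-2$. Thus the truncation of $\cO_L$, which is
assumed to be given in \cite{LL}, Proposition 7.6, can itself be read off
from $\cX_N$.

\begin{remark}
(1) Suppose $\cX$ is a complete intersection in projective space. Any
lifts to $\cO_{K_o}$ of its equations modulo $\pi^{N+1}$ define a flat
scheme $\cX_o$ with $\cX_{o,N}\simeq\cX_N$. It is regular, because
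regularity is detected modulo $\pi^2$. So Theorem~\ref{models} applies,
even when $K$ and $K_o$ have different characteristics.

(2) Taking $\cX_o=\Spec\cO_L$ for a finite extension $L/K$ gives a form
of Krasner's lemma. If a cover of $\cX_K$ is bounded by $\cX_N$, its
fiber over a point of $\cX(\cO_L)$ depends only on the class of that
point modulo $\pi^{N+1}$. Moreover $G_L^{(N+1)e_{L/K}}$ acts trivially on
this fiber.
\end{remark}

\section{Logarithmic truncations}\label{log}

Deligne's truncations retain the module $\mathfrak m/\mathfrak m^{m+1}$
as well as the ring $\cO_K/\mathfrak m^m$, and this gains one step in the
ramification filtration. The same gain is available in every dimension.

Let $\fX$ be a regular lifting of $D=\sum m_iD_i$, with $p$ nilpotent on
$D$ and $D_\red$ $F$-finite. We now allow all $m_i\ge1$, and we assume
that $\sum D_i$ has simple normal crossings. The \emph{logarithmic
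truncation} of $\fX$ is the scheme $D$ together with the line bundles
$\cO_\fX(-D_i)|_D$ and their maps to $\cO_D$. Denote by $G^a_{K,\log}$
the logarithmic ramification groups. For perfect residue fields they are
the classical upper numbering groups. By \cite{AS}, Proposition 3.15 and
Theorem 3.16, we have
\[G_K^{a+1}\subseteq G^a_{K,\log}\subseteq G_K^a,\qquad
G^a_{K,\log}=\bigcap_{b<a}G^b_{K,\log}\]
for rational $a>0$, and $G^{na}_{K',\log}=G^a_{K,\log}$ if $K'/K$ is
tamely ramified of index $n$.

\begin{theorem}\label{logthm}
The category of covers of $\fX_\eta$ on which every
$G^{m_i}_{K_i,\log}$ acts trivially is determined by the logarithmic
truncation of $\fX$.
\end{theorem}

\begin{proof}
For $n\ge2$ prime to $p$, let $\fX[n]$ be the stack obtained by
extracting an $n$-th root of each $D_i$. It is a regular formal
Deligne--Mumford stack with generic fiber $\fX_\eta$. The preimage $D[n]$
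of $D$ has multiplicities $nm_i\ge2$. It is the root stack of the
logarithmic truncation, so it depends only on the latter.

An affine scheme $U$ \'etale over $D[n]$ lifts uniquely to a formal
scheme \'etale over $\fX[n]$, which is a regular lifting of $U$. By
Lemma~\ref{functor}, Theorem~\ref{main} is compatible with the maps
between such $U$. By \'etale descent, $\lim_U\Cov(U^\natural)$ is
therefore equivalent to the category $\mathcal C_n$ of covers of
$\fX_\eta$ on which each $G^{nm_i}_{K_i(n)}$ acts trivially. Here
$K_i(n)$ is obtained from $K_i$ by adjoining an $n$-th root of a
uniformizer; the choice does not matter, as the groups are unchanged by
unramified extensions. So $\mathcal C_n$ is determined by the logarithmic
truncation. Applying Lemma~\ref{functor} to $\fX[n']\to\fX[n]$, we see
that the same is true of the inclusions
$\mathcal C_n\subseteq\mathcal C_{n'}$ for $n\mid n'$.

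The properties recalled above give
\[G^{m_i}_{K_i,\log}\subseteq G^{nm_i}_{K_i(n)}\subseteq
G^{m_i-1/n}_{K_i,\log}.\]
By compactness, if $G^{m_i}_{K_i,\log}$ acts trivially on a cover, then
so does $G^{m_i-1/n}_{K_i,\log}$ for large $n$. Hence the category in the
statement is the union of the $\mathcal C_n$.
\end{proof}

\end{document}
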